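\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,paralist}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title{Generic factors, centralizers, and subshifts without characteristic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A probability measure on a subshift is characteristic if all automorphisms of the subshift preserve it. Frisch and Tamuz raised the problem whether there is any subshift, over any countable group, that has no such measure. We show that there is one over every countable group which is not locally virtually cyclic. Over $\Z^2$ our example has only $e^{O(r)}$ patterns of diameter $r$, so the growth condition under which Frisch and Tamuz obtain characteristic measures is sharp. Over $\Z^d$ with $d\geqslant5$ we construct a \emph{minimal} subshift without characteristic measures. The minimal systems of this kind found by Frisch, Seward and Zucker are not subshifts. As in work of Keller, we transport automorphisms along a generic factor map. The minimal example is a generic factor of a system on which a non-amenable group of automorphisms acts equicontinuously. These automorphisms pass to the factor, but their invariant measures do not.
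\end{abstract}

\section{Introduction}

Let $G$ be a countable group and $A$ a finite set. A $G$-subshift is a non-empty closed set $X\subseteq A^G$ which is invariant under the shifts $(gx)(h)=x(g^{-1}h)$. Its centralizer $\Aut(X)$ consists of its automorphisms, i.e.\ of the homeomorphisms commuting with all shifts. Frisch and Tamuz \cite{FT} call a Borel probability measure on $X$ \emph{characteristic} if it is invariant under $\Aut(X)$. Such a measure exists if $X$ is uniquely ergodic, has a unique measure of maximal entropy, or contains a finite orbit. In general its existence is not clear, because $\Aut(X)$ is often non-amenable.

For finitely generated $G$ it is proved in \cite{FT} that $X$ has a characteristic measure whenever
\begin{equation}\label{eq:FT}
\liminf_{r\to\infty}\frac1r\log N_X(r)=0,
\end{equation}
where $N_X(r)$ counts the patterns of $X$ on a ball of radius $r$. This covers all $\Z$-subshifts of entropy zero. Further classes of $\Z$-subshifts are treated by Cyr and Kra \cite{CK} and by Coles, Cyr, Kra and Pavlov \cite{CCKP}. Besides the case $G=\Z$, which is not our subject, Frisch and Tamuz point out two problems. Is there any countable group with a subshift that has no characteristic measure? Is there a minimal system that has none? Frisch, Seward and Zucker \cite{FSZ} solved the second one for all countably infinite groups, by systems which are not subshifts. To our knowledge the first one has remained open. We solve it, and for suitable groups we obtain one system that answers both questions.

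For the minimal examples we borrow the language of generic factors from Keller's paper \cite{Keller}. The subshift of the square-free numbers has no non-trivial equicontinuous factor. But it has an equicontinuous \emph{generic} factor, in the sense of Huang and Ye \cite{HY}: the factor map is defined and continuous on a residual set only. Keller observed that this is enough to transport automorphisms, and he determined the centralizer from its action on that factor. We go in the opposite direction. We start from a system whose automorphisms are easy to write down and transport them to a subshift which is a generic factor of it. A generic factor map preserves minimality, but it need not transport measures, because its domain may be a null set.

In Section~\ref{sec:generic} we state the results and reduce them to two constructions. One is a sparse network in $G$, which we call a relay. The other one is an action of a virtually free group which has no invariant measure and is given by local rules. Storing a point of a Cantor set redundantly in a multidimensional configuration is a familiar device from the simulation theorems \cite{Hochman,DRS,AS}. What we need in addition is that block maps can update the stored point.

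In Section~\ref{sec:relays} we construct relays on all groups that are not locally virtually cyclic. This gives subshifts without characteristic measures over all these groups (Theorem~\ref{theo:all}).

In Section~\ref{sec:minimal} we construct a generic factor of a profinite action which is given by local rules and has no invariant measure. This gives the minimal examples (Theorem~\ref{theo:minimal}).

\section{Generic factors and characteristic measures}\label{sec:generic}

All systems are actions of countable groups by homeomorphisms of compact metrizable spaces.

\begin{definition}
$(X,G)$ is a \emph{generic factor} of $(Z,G)$ if there are an invariant residual set $Z_0\subseteq Z$ and a continuous equivariant map $\pi:Z_0\to X$ with dense image.\footnote{In \cite{HY,Keller} the term refers to the case where $Z_0$ is the set of all transitive points. Maps defined on smaller invariant dense sets are also studied in \cite[Sec.~2]{Keller}. We take the notion from there, but our proofs do not depend on the theorems of that paper.}
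\end{definition}

A group is \emph{locally virtually cyclic} if each of its finitely generated subgroups has a cyclic subgroup of finite index. These are our two results:

\begin{theorem}\label{theo:all}
\begin{compactenum}[a)]
\item Every countable group $G$ which is not locally virtually cyclic has a subshift $X$ without characteristic measures.
\item For $G=\Z^2$ one can achieve $\log N_X(r)=O(r)$.
\end{compactenum}
\end{theorem}

\begin{theorem}\label{theo:minimal}
If the countable groups $G_1$ and $G_2$ are not locally virtually cyclic, then $\Z\times G_1\times G_2$ has a minimal subshift without characteristic measures. In particular this holds for $\Z^d$ with $d\geqslant5$.
\end{theorem}
\noindent The proofs are completed in Subsections~\ref{subsec:proof-all} and~\ref{subsec:proof-minimal}.

\begin{remark}
\begin{compactenum}[a)]
\item Characteristic measures are not required to be shift invariant.
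\item By Theorem~\ref{theo:all}b, finiteness of the lower limit in \eqref{eq:FT} does not guarantee a characteristic measure.
\item We do not decide whether there are minimal examples over $\Z^2$, $\Z^3$ and $\Z^4$.
\end{compactenum}
\end{remark}

\subsection{Transporting automorphisms}

Throughout, $S$ is a set of four letters, $\square$ is a blank symbol, and
\[
\Gamma:=\langle S\mid a^2=e\ (a\in S)\rangle .
\]
Elements of $\Gamma$ are reduced words, i.e.\ words without two equal consecutive letters. For a finite or infinite reduced word $u$, the word $au$ arises by deleting the first letter of $u$ if this is $a$, and by prefixing $a$ otherwise. A function $o$ from a $\Gamma$-set to $S\cup\{\square\}$ is \emph{paradoxical} if, for each point $x$,
\begin{equation}\label{eq:paradox}
\text{at least three letters $a\in S$ satisfy $o(x)=a$ or $o(ax)=a$.}
\end{equation}

\begin{lemma}\label{lemma:transport}
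Let the $G$-subshift $X$ be a generic factor of $(Z,G)$ via $\pi:Z_0\to X$. Let $\Gamma$ act on $Z_0$, commuting with $G$. Suppose that, for each $a\in S$, the symbol $\pi(az)(e)$ is determined by the restriction of $\pi(z)$ to a fixed finite subset of $G$.
\begin{compactenum}[a)]
\item $\Gamma$ acts on $X$ by automorphisms in such a way that $\pi$ is $\Gamma$-equivariant.
\item If a continuous $o:X\to S\cup\{\square\}$ satisfies \eqref{eq:paradox} on $\pi(Z_0)$, then $X$ has no characteristic measure.
\item If $(Z,G)$ is minimal, then so is $(X,G)$.
\end{compactenum}
\end{lemma}
\begin{proof}
a) Each pattern of $X$ occurs in $\pi(Z_0)$. So there is a block map $F_a$ on $X$ with $F_a(\pi z)=\pi(az)$. By density, $F_a(X)\subseteq X$ and $F_a^2=\mathrm{id}_X$. These are the only relations of $\Gamma$.

b) By continuity, \eqref{eq:paradox} holds on all of $X$. Integrating it against a $\Gamma$-invariant probability measure $\mu$ would give $3\leqslant\sum_{a\in S}2\mu\{o=a\}\leqslant2$.

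c) Let $U\subseteq X$ be clopen and non-empty. Then $\pi^{-1}(U)=V\cap Z_0$ for a non-empty open $V\subseteq Z$. Finitely many translates of $V$ cover $Z$. The corresponding translates of $U$ cover $\pi(Z_0)$, and hence its closure $X$.
\end{proof}

\subsection{Relays and charts}

\begin{definition}
A \emph{relay} on $G$ is a sequence $(V_t)_{t\geqslant0}$ of subsets of $G$ with $V_0=G$, such that
\begin{compactenum}[(i)]
\item there is a finite set $E\subseteq G$ with $V_t\subseteq V_{t+1}E$ and $V_{t+1}\subseteq V_tE$ for all $t$, and
\item the function $\sum_t1_{V_t}$ is bounded.
\end{compactenum}
\end{definition}
\noindent In $\Z$, condition (i) forces $V_t$ to have density at least $\mathrm{const}/t$, which contradicts (ii). So our construction does not apply to this group.

\begin{definition}\label{def:chart}
Let $(W,\Gamma)$ be a system. A \emph{chart of rank $m$} is a family of continuous maps $f_t$ $(t\in\Z^m)$ from $W$ to one finite set, such that for some integer $b$ the following holds.
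\begin{compactenum}[(i)]
\item For each $a\in S$ there is a rule, not depending on $t$ or $z$, which computes $f_t(az)$ from the array of the values
\[
f_{(\epsilon_1t_1+j_1,\dots,\epsilon_mt_m+j_m)}(z)\qquad(\epsilon_i\in\{0,1\},\ |j_i|\leqslant b).
\]
\item Some paradoxical function on $W$ depends only on the $f_t$ with $\|t\|_\infty\leqslant b$.
\end{compactenum}
\end{definition}

\begin{example}\label{ex:boundary}
Let $\partial\Gamma$ be the space of infinite reduced words $\xi=\xi_1\xi_2\dots$. Put $f_t(\xi)=\xi_t$ for $t\geqslant1$ and $f_t=\square$ for $t\leqslant0$. A generator $a$ moves the word one place to the left if $\xi_1=a$. Otherwise it moves the word to the right and inserts $a$ next to the blanks. As $f_1$ is paradoxical, this is a chart of rank one.
\end{example}

\begin{proposition}\label{prop:encoding}
Let $G=G_0\times G_1\times\dots\times G_m$, where $G_1,\dots,G_m$ carry relays, and let $(W,\Gamma)$ have a chart of rank $m$. Let $(Y,G_0\times\Gamma)$ be a system, $Y_0\subseteq Y$ an invariant residual set, and $\psi:Y_0\to W$ continuous and $\Gamma$-equivariant. Then there is a $G$-subshift without characteristic measures, which is minimal if $(Y,G_0)$ is minimal.
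\end{proposition}
\begin{proof}
We first encode the relay $(V_t)$ of one factor $G_i$ by a finite alphabet. For a large constant $C$ call the elements of $G_i\times\{1,\dots,C\}$ \emph{slots}. Give each slot an \emph{index} in $\Z$, such that $(g,1)$ has index $0$ and the indices occurring at $g$ are exactly the $t$ with $g\in V_{|t|}$. For each slot $(g,c)$, of index $t$ say, choose two \emph{pointers} $(h^\pm,c^\pm)$ with $h^\pm\in E^{-1}$, such that $(gh^\pm,c^\pm)$ has index $t\pm1$. Let $u^*(g)$ record the pointers and the signs of the indices of the slots at $g$. Let $T_i$ be a minimal subset of the orbit closure of $u^*$.

For $u\in T_i$ define the index $\tau(u;g,c)\in\Z\cup\{\infty\}$ as follows. Follow the ``$-$''-pointers if the sign of the slot is positive, and the ``$+$''-pointers if it is negative. The index is the number of steps needed to reach a slot of sign $0$, taken with the sign of the initial slot. It is $\infty$ if no such slot is reached. On each finite set, $u$ agrees with a translate of $u^*$. Hence $(g,1)$ still has index $0$, and the pointers of a slot of finite index $t$ still lead to slots of index $t\pm1$.

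The set where $\tau(\cdot\,;g,c)$ is finite is open, and $\tau(\cdot\,;g,c)$ is locally constant outside the boundary of this set. So the set $T_i^0$ of points at which all these functions are locally constant is residual, and it is invariant.

Let $G$ act coordinatewise on $Z:=Y\times T_1\times\dots\times T_m$, and let $\Gamma$ act on the first coordinate. If $(Y,G_0)$ is minimal, then so is $(Z,G)$. For $z=(y,u_1,\dots,u_m)$ in $Z_0:=Y_0\times T_1^0\times\dots\times T_m^0$ and $g=(g_0,\dots,g_m)$, let the symbol $\pi(z)(g)$ consist of $u_1(g_1),\dots,u_m(g_m)$ and, for each $(c_1,\dots,c_m)$, of the entry
\[
f_t\big(\psi(g_0^{-1}y)\big),\qquad\text{where }t_i=\tau(u_i;g_i,c_i).
\]
If some $t_i$ is $\infty$, the entry is an extra symbol $*$. The map $\pi$ is continuous and $G$-equivariant. Let $X$ be the closure of its image.

When $z$ is replaced by $az$, the $u_i$ and the entries $*$ do not change. Any other entry changes according to the rule in Definition~\ref{def:chart}(i). Each argument of this rule is an entry of $\pi(z)$ at a nearby place: in the $i$-th factor, start from $(g_i,c_i)$ if $\epsilon_i=1$ and from $(g_i,1)$ if $\epsilon_i=0$, and follow $|j_i|$ pointers. In the same way, the value of the paradoxical function at $\psi(y)$ is determined by $\pi(z)$ on a fixed finite set. Now Lemma~\ref{lemma:transport} applies.
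\end{proof}

\section{Existence of relays}\label{sec:relays}

When constructing a relay it suffices to make $V_0$ syndetic, since it can be replaced by $G$ afterwards.

\subsection{The lattice $\Z^2$}\label{subsec:Z2}

For $j\geqslant0$ let $L_j$ be the set of points whose two coordinates both have $2$-adic valuation $j$. Each point of $L_j$ differs from exactly one point of $L_{j+1}$ by a vector $(\pm2^j,\pm2^j)$. Join it to that point by $2^j$ horizontal steps followed by $2^j$ vertical steps, and call this a path of scale $j$. For $0\leqslant i<2^{j+1}$ and $t=2^{j+1}-2+i$, let $V_t$ be the set of points reached after $i$ steps on the paths of scale $j$.

Condition (i) is clear. Horizontal pieces of scale $j$ lie in rows of valuation $j$, and vertical ones in columns of valuation $j+1$. Within one scale, the number $i$ is determined by the distance to $L_{j+1}$. So each point belongs to at most two of the sets $V_t$, and we obtain a relay.

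\subsection{Groups of superpolynomial growth}

In this subsection $G$ is finitely generated and carries a left invariant word metric. The ball of radius $r$ around $e$ is $B(r)$.

We use the Lov\'asz local lemma \cite[Ch.~5]{AlonSpencer} in the following form, which follows from the finite one by compactness. Consider countably many events of probability at most $p$, each determined by finitely many members of a family of independent finite-valued random variables. If each event shares variables with at most $\Delta\geqslant1$ others, and if $6p\Delta\leqslant1$, then some outcome avoids all the events.

\begin{proposition}\label{prop:superpoly}
If $\log|B(r)|/\log r\to\infty$, then $G$ carries a relay.
\end{proposition}
\begin{proof}
\emph{Notations.} All scales $i,j,m$ below are large integers. For each $j$, some sphere of radius $n_j\leqslant2^{j/10}$ has at least $16^j$ elements. Fix a set $\cG_j$ of $16^j$ geodesics of length $n_j$ which start at $e$ and have distinct endpoints, and let $Q_j$ be the set of these endpoints. A \emph{$j$-path} is a translate $g\gamma$ with $\gamma\in\cG_j$. It runs from its \emph{foot} $g$ to its \emph{head}. Each point is the foot of $16^j$ and the head of $16^j$ such paths. Fix $\kappa>0$ with $|B(\kappa j)|\leqslant2^{j/10}$ for all $j$, and put $k=64$.

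An \emph{$i$-window} is a set $gQ_ih$, where $h$ lies within distance $\kappa(i+1)$ of a member of $\cG_{i+1}$. Its diameter is $O(2^{i/10})$. For $i<j$ cut each of the sets $Q_ih$ into $\lceil16^i2^{-j}\rceil$ pieces with at most $2^j$ elements. The left translates of these pieces and the singletons are the \emph{$j$-test sets}. Up to translation there are at most $2^{9j}$ of them. For a $j$-test set $U$ let
\[
q_U(y):=32\cdot16^{-j}\cdot\#\{\text{$j$-paths with head $y$ that meet $U$}\}.
\]
Then
\begin{equation}\label{eq:q}
\sum_{y\in G}q_U(y)\leqslant32\,|U|\,(n_j+1)\leqslant4^j.
\end{equation}

Fix $N$. We shall choose families $\cP_N,\cP_{N-1},\dots,\cP_{j_0}$, in this order, where $\cP_j$ consists of $j$-paths (repetitions are allowed) and $j_0$ does not depend on $N$. They are preceded by a set $\cP_{N+1}$ of points, each of which counts as its own foot. A $j$-path is \emph{free} if its distance from all members of the $\cP_m$ with $j+2\leqslant m\leqslant N$ exceeds $\kappa j$. A point is \emph{$j$-good} if at least $3/4$ of the $j$-paths with this foot are free. We require (R1) and (R2) for $j\leqslant N$, and (R3) and (R4) for $j\leqslant N+1$.
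\begin{compactenum}[(R1)]
\item Each member of $\cP_j$ is free, and its head is the foot of a member of $\cP_{j+1}$, its \emph{parent}.
\item Each $j$-test set meets at most $32k$ members of $\cP_j$.
\item For each $(j-1)$-good point $g$ there are at least $2^{j-3}$ pairs $(P,\gamma)\in\cP_j\times\cG_{j-1}$ such that $g\gamma$ is free and its head is the foot of $P$.
\item For each $(j-1)$-test set $U$, the sum of $\prod_{P\in I}q_U(\text{foot of }P)$ over all $k$-element subfamilies $I$ of $\cP_j$ is at most $2^{-(j-1)k/2}$.
\end{compactenum}

\smallskip\noindent
\emph{Most points are good.} Suppose that (R1) and (R2) hold at the scales $m\geqslant j+2$. We claim that
\begin{equation}\label{eq:good}
\text{for each $g$, at least $3/4$ of the points of $gQ_{j-1}$ are $j$-good.}
\end{equation}
Let $i=j-1$, let $H$ be the union of all paths in the $\cP_m$ with $j+2\leqslant m\leqslant N$, and let $J$ be an $i$-window. If $\kappa m\geqslant\operatorname{diam}J$ and a member of $\cP_m$ meets $J$, then by (R1) no member of a scale $\geqslant m+2$ does. So only $O(2^{i/10})$ scales contribute to $H\cap J$. By (R2), scale $m$ contributes at most $32k(16^i2^{-m}+1)$ paths. Altogether these are $O(8^i)$ paths, and each of them, being a geodesic, has $O(2^{i/10})$ points in $J$. Thus $|H\cap J|=O(2^{-9i/10})\,|J|$.

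The $\kappa j$-neighbourhood of a geodesic $\gamma\in\cG_j$ has $O(2^{2i/10})$ elements $h$. Hence the proportion of pairs $(q,\gamma)\in Q_i\times\cG_j$ for which $gq\gamma$ is not free is $O(2^{-7i/10})$. The implied constants do not depend on $N$. For large $j$ this proportion is at most $1/16$, and \eqref{eq:good} follows.

\smallskip\noindent
\emph{The random choice.} For $j=N+1$ each point performs one trial, and joins $\cP_{N+1}$ with probability $8^{-N}$. For $j\leqslant N$ use (R3) at scale $j+1$ to designate, for each $j$-good point, exactly $2^{j-2}$ of its pairs $(P,\gamma)$. Each $P\in\cP_{j+1}$ performs $32$ trials. A trial picks $\gamma\in\cG_j$ uniformly. If $(P,\gamma)$ is designated, then the translate of $\gamma$ whose head is the foot of $P$ joins $\cP_j$. All trials are independent.

This ensures (R1). In both cases the expected number of members of $\cP_j$ with foot $y$ is $8^{1-j}$ if $y$ is $j$-good, and $0$ otherwise. We estimate the probability that a single instance of one of the other requirements fails.
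\begin{compactitem}
\item If (R2) fails for $U$, then $k$ different parents have produced paths that meet $U$. By (R4) at scale $j+1$, this has probability at most $2^{-jk/2}$.
\item Let $g$ be $(j-1)$-good. By \eqref{eq:good}, at least half of the $(j-1)$-paths with foot $g$ are free and have a $j$-good head. So the number in (R3) is a sum of independent $\{0,1\}$-valued variables, with mean at least $\frac12\,16^{j-1}8^{1-j}=2^{j-2}$. By Chernoff's bound, (R3) fails with probability at most $\exp(-2^{j-5})$.
\item By independence and \eqref{eq:q}, the sum in (R4) has mean at most $(8^{1-j}4^{j-1})^k=2^{-(j-1)k}$. So (R4) fails with probability at most $2^{-(j-1)k/2}$.
\end{compactitem}
All three bounds are at most $2^{-32(j-1)}$. Regard the finitely many trials performed at one point as a single random variable. Up to translation there are at most $2^{10j}$ instances of the requirements, and each depends on the trials in the corresponding translate of a fixed set with at most $2^{10j}$ points. So the local lemma applies with $\Delta=2^{30j}$, and $\cP_j$ exists for all $j\geqslant j_0$ if $j_0$ is large.

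\smallskip\noindent
\emph{Passing to the limit.} Keep only the members of $\cP_{j_0}$ and their ancestors of scales $\leqslant N$. Let $t_j=n_{j_0}+\dots+n_{j-1}$, and number the points of each remaining $j$-path, from foot to head, by $t_j,\dots,t_{j+1}$. Let $V_t^N$ be the set of points that receive the number $t$. For $t<t_{N+1}$, each point of $V_t^N$ is adjacent to a point of $V_{t+1}^N$, and conversely. By (R1) a point lies on paths of at most two scales, so by (R2) it receives at most $64k$ numbers. By \eqref{eq:good} for $j_0-1$ and (R3) for $j_0$, every point is within distance $n_{j_0-2}+n_{j_0-1}$ of $V_0^N$. These bounds do not depend on $N$. A pointwise limit of the sets $V_t^N$ along a subsequence $N\to\infty$ therefore yields a relay.
\end{proof}

\subsection{Subshifts over groups that are not locally virtually cyclic}\label{subsec:proof-all}

\begin{lemma}\label{lemma:relay}
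Every countable group $G$ which is not locally virtually cyclic carries a relay.
\end{lemma}
\begin{proof}
A relay on a subgroup can be copied to all its left cosets, so it suffices to find a subgroup with a relay. Let $H\leqslant G$ be finitely generated and not virtually cyclic. If $H$ is virtually nilpotent, it contains $\Z^2$. Otherwise Proposition~\ref{prop:superpoly} applies to $H$. Indeed, by Gromov's theorem in the version of van den Dries and Wilkie \cite{Gromov,vdDW}, a finitely generated group is virtually nilpotent as soon as a fixed polynomial bounds $|B(r)|$ for infinitely many $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:all}]
a) Apply Proposition~\ref{prop:encoding} with $m=1$, trivial $G_0$, $G_1=G$, $Y_0=Y=W=\partial\Gamma$ and $\psi=\mathrm{id}$. The relay and the chart are provided by Lemma~\ref{lemma:relay} and Example~\ref{ex:boundary}.

b) Use the relay of Subsection~\ref{subsec:Z2}. Reserve fixed slots for horizontal and for vertical pieces, and give unused slots the index $0$. Choose the pointers of the slots of scale $j$ periodically modulo $2^{j+2}\Z^2$, where the index $0$ counts as scale $0$. Outside the rows and columns whose number is divisible by $2^{n+1}$, the indices are then smaller than $2^{n+2}$ in absolute value, and indices and pointers have period $2^{n+2}$. Up to a translation, the same holds for each point of the orbit closure of $u^*$.

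A square of side $2^n$ meets at most one of these rows and one of these columns. So the pattern of $\pi(\xi,u)$ on it is determined by a translation modulo $2^{n+2}\Z^2$, by the first $2^{n+2}$ letters of $\xi$, and by at most $2^{n+1}$ further symbols. This leaves $\exp O(2^n)$ possibilities.
\end{proof}

\section{Minimal subshifts}\label{sec:minimal}

In the examples above, $\xi\in\partial\Gamma$ is a continuous shift invariant function of the configuration, so they are far from minimal. We now replace $\partial\Gamma$ by an almost 1-1 extension $W$ of a profinite $\Gamma$-action. That such extensions can lack invariant measures is known, see \cite{CG}. We need one with a chart of finite rank.

\subsection{Arrow fields over a profinite action}

\paragraph{Notations}
We regard $\Gamma$ as a tree with root $e$ and edges $\{v,va\}$. A path starting at a given vertex is identified with the word of its edge labels. Distances between edges are measured between midpoints. For a vertex $v$ and an edge $s$, let $\ell(v,s)\geqslant1$ be the length of the shortest path from $v$ that traverses $s$. For $n\geqslant0$ put
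\[
\rho_n:=10^{4n+4},\qquad D_n:=1000\rho_n .
\]

\paragraph{The profinite action}
Fix $a_0\in S$. Let $\Omega_n$ be the set of reduced words of length at most $D_n$ that end in $a_0$. A letter $a$ acts on $\Omega_n$ as an involution: it maps $w$ to $aw$ if $aw\in\Omega_n$, and fixes $w$ otherwise. This defines an action of $\Gamma$ on $\Omega:=\prod_{n\geqslant0}\Omega_n$.

Given $\omega\in\Omega$, an \emph{$n$-site} is an edge $\{v,va_0\}$ with $v^{-1}\omega_n=a_0$. For any vertex $v$, the path from $v$ labelled $v^{-1}\omega_n$ ends by traversing an $n$-site. Conversely, if $s$ is an $n$-site and $\ell(v,s)\leqslant D_n$, then $v^{-1}\omega_n$ is the shortest path from $v$ that traverses $s$. So for each $v$ there is exactly one $n$-site $s$ with $\ell(v,s)\leqslant D_n$.

\paragraph{Arrow fields}
An \emph{arrow field} is a map $O:\Gamma\to S\cup\{\square\}$. If $O(v)=a$, we draw an arrow from $v$ to $va$. An edge without arrows is a \emph{cut}. The field is \emph{$n$-admissible} if
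\begin{compactenum}[(i)]
\item no edge carries two arrows,
\item each vertex with $O(v)=\square$ is an endpoint of a cut, and
\item distinct cuts have distance greater than $10\rho_n$.
\end{compactenum}
For an $(n+1)$-admissible field $O$ we define a new field $\Phi_n(\omega_n,O)$. The \emph{radius} of an $n$-site $s$ is
\[
R(s):=\begin{cases}200\rho_n&\text{if $O$ has a cut within distance $150\rho_n$ of $s$,}\\100\rho_n&\text{otherwise.}\end{cases}
\]
The \emph{core} of $s$ is $\{v:\ell(v,s)\leqslant R(s)\}$. Its boundary edges are those at distance $R(s)$ from $s$. Because of (iii),
\begin{equation}\label{eq:margin}
|\operatorname{dist}(s,s')-R(s)|\geqslant50\rho_n\quad\text{for each cut $s'$ of $O$.}
\end{equation}
In $\Phi_n(\omega_n,O)$ the two endpoints of $s$ have no outgoing arrow, and the other vertices of its core point towards $s$. Vertices outside all cores keep their arrows. A boundary edge of a core is an \emph{exit} if its $O$-arrow leaves the core.

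\begin{lemma}
$\Phi_n(\omega_n,O)$ is $n$-admissible. Its cuts are the $n$-sites, the exits, and the cuts of $O$ outside the cores.
\end{lemma}
\begin{proof}
By \eqref{eq:margin}, no boundary edge is a cut of $O$. This gives the list of cuts, and also (i) and (ii). Different cores are more than $D_n$ apart. In view of \eqref{eq:margin}, it remains to check (iii) for two exits of the same core. Their inner endpoints are distinct and spend their $O$-arrows on the exits. The path between these endpoints has more edges than interior vertices, so it contains a cut of $O$. This cut has distance at least $50\rho_n$ from both exits.
\end{proof}

Let $W$ be the set of all $(\omega,O_0,O_1,\dots)$ with $\omega\in\Omega$, such that $O_n$ is $n$-admissible and $O_n=\Phi_n(\omega_n,O_{n+1})$ for all $n$. The value $O_n(v)$ depends only on $\omega_n$ and on $O_{n+1}$ within distance $D_n$ of $v$. So $W$ is compact. The group $\Gamma$ acts on it, with $(\gamma O)(v)=O(\gamma^{-1}v)$. Applying $a\in S$ amounts to moving the root to its neighbour $a$.

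\begin{lemma}\label{lemma:generic}
There are a $\Gamma$-invariant residual set $\Omega^0\subseteq\Omega$ and a continuous equivariant map $\varphi:\Omega^0\to W$.
\end{lemma}
\begin{proof}
The projection $W\to\Omega$ is onto: let all arrows of $O_N$ point towards one end of the tree, define $O_{N-1},\dots,O_0$ by the recursion, and take a limit point as $N\to\infty$. Let $\Omega^0$ be the set of points with only one preimage, and let $\varphi$ be the inverse map on it. This map is equivariant, and it is continuous by compactness.

If $\omega_m=a_0$, the root is an endpoint of an $m$-site, so $O_m$ is determined within distance $99\rho_m$ of the root. As $\sum_{n<m}D_n<\rho_m$, all $O_n$ with $n\leqslant m$ are then determined by $\omega$ within distance $98\rho_m$ of the root. Hence $\Omega^0$ contains the dense $G_\delta$-set of those $\omega$ for which $\omega_m=a_0$ infinitely often.
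\end{proof}

\subsection{A chart of rank two}

\begin{proposition}\label{prop:chart}
$(W,\Gamma)$ has a chart of rank two.
\end{proposition}

The first coordinate of the chart will be the level $n$. The point of the proof is that, after a move of the root, the data of level $n$ can be updated from the present data of the levels $n$ and $n+1$ alone.

\paragraph{The data passed between levels}
Write $u|_r$ for the first $r$ letters of a word $u$ (all of them, if $u$ is shorter). We define three functions on $W$.
\begin{compactitem}
\item $d_n$ is the least value of $\ell(e,s)$ over the cuts $s$ of $O_n$, or $\infty$ if there are no cuts.
\item $x_n:=\bar x_n|_{\rho_n}$, where $\bar x_n$ is the path from the root that follows the arrows of $O_n$.
\item If $d_n\leqslant\rho_n$, then $y_n:=\bar y_n|_{\rho_n}$, where $\bar y_n$ runs from the root across the nearest cut and then follows the arrows of $O_n$. Otherwise $y_n$ is empty.
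\end{compactitem}
These words are reduced, and $x_n,y_n$ are continuous functions.

\paragraph{Registers and counters}
Fix $n$, and write $\rho=\rho_n$, $\rho'=\rho_{n+1}$, $D=D_n$. \emph{All alphabets, rules and bounds below, and the number of registers, are independent of $n$.}

A \emph{register} is a continuous map from $W$ to a full shift over $\Z$. A word is regarded as a sequence with its letters at the positions $1,2,\dots$ and blanks elsewhere. For a continuous $f:W\to\Z$, let $[f]$ be the register whose entry at $t$ is $1_{\{f\geqslant t\}}$. A finite-valued function on $W$ is \emph{readable} from a list of registers if it is a function of their entries at bounded distance from $0$. A register is \emph{derived} from the list if its entry at $t$ is computed, by a rule not depending on $t$, from their entries at bounded distance from $0$ and from $t$. Being derived is a transitive notion.

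We build a list $\cR_n$ step by step. Unless we say otherwise, ``readable'' and ``derived'' refer to $\cR_n$ together with $x_{n+1}$ and $y_{n+1}$. A register $r$ is \emph{maintained} if $r\circ a$ is derived for each $a\in S$. Our goal is:
\begin{equation}\label{eq:goal}
\text{all members of $\cR_n$ are maintained, and $x_n,y_n$ are derived from $\cR_n$ alone.}
\end{equation}
Constant registers are maintained. We include $[0]$, $[\rho]$ and $[\rho'-1]$. Then $au$, $u|_\rho$ and $u|_{\rho'-1}$ are derived whenever the word $u$ is.

A continuous $f:W\to\Z$ is a \emph{counter} if its increments $f\circ a-f$ are bounded and readable. Then $[f]$ is maintained. We put $[f]$ into $\cR_n$ for each counter that we use, so that comparisons of $f$ with bounded constants are readable from $\cR_n$. Sums and differences of counters are counters, and so are constants, even if they depend on $n$. Therefore minima and maxima of counters are counters. So is $\lceil f/2\rceil$, after adding a register that holds the parity of $f$.

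\paragraph{The basic registers}
Define
\[
w:=\omega_n,\qquad\ell:=|w|,\qquad\delta:=\min(d_{n+1},\rho'),\qquad x':=x_{n+1}|_{\rho'-1}.
\]
Let $y':=y_{n+1}|_{\rho'-1}$ if $\delta<\rho'$, and let $y'$ be empty otherwise. Finally let $p:=y'|_\delta$. If $\delta<\rho'$, this is the shortest path from the root that traverses the nearest cut of $O_{n+1}$. Put $w,x',y',p,[\ell],[\ell-D],[\delta]$ and $[\delta-\rho']$ into $\cR_n$.

\begin{lemma}\label{lemma:basic}
These registers are maintained, and $\ell$ and $\delta$ are counters.
\end{lemma}
\begin{proof}
Whether $a$ shortens, extends or fixes $w$ is readable from $w$ and $[\ell-D]$. This settles $w$ and $\ell$. In the remainder we omit the index $n+1$.

The edge $\{e,a\}$ is a cut if and only if $\delta=1$ and $y$ begins with $a$, which is readable. In this case $\delta$ does not change, $\bar x\circ a=a\bar y$ and $\bar y\circ a=a\bar x$.

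If the edge is not a cut, then $\bar x\circ a=a\bar x$. If moreover $y$ is empty, then $d>\rho'$, so that $\delta$ remains $\rho'$ and $y'$ remains empty. If $y$ is not empty, then $d=\delta$, and by admissibility the nearest cut remains the same. Hence $\bar y$ is replaced by $a\bar y$, and $d$ decreases or increases by one according to whether $y$ begins with $a$ or not.

In each case the first $\rho'-1$ letters of the new words are obtained from the first $\rho'$ letters of the old ones. Finally, $p\circ a$ is derived from $y'\circ a$ and $[\delta]\circ a$.
\end{proof}

\paragraph{Comparing two paths}
We shall need the length of the common prefix of two long words. This is not a counter, because it can jump when the root passes to another site or crosses a cut. So we let the comparison advance gradually while the root moves away from these places.

\begin{lemma}\label{lemma:compare}
Let $u\in\cR_n$ be a reduced word, and let $c$ be the length of the longest common prefix of $w$ and $u$. Let $\theta\geqslant0$ and $f$ be counters. Suppose that for each $a\in S$ a readable set of points of $W$ is declared exceptional, such that
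\begin{compactenum}[(i)]
\item at the other points, $w\circ a=aw$ and $(u\circ a)|_D=(au)|_D$,
\item at exceptional points, $\min(c,\theta)\leqslant1$ both before and after applying $a$.
\end{compactenum}
Then we can add maintained registers to $\cR_n$, such that a function readable from $\cR_n$ agrees with $1_{\{c\geqslant f\}}$ wherever $\theta\geqslant D+|f|$.
\end{lemma}
\begin{proof}
At a non-exceptional point the increment $\eta:=c\circ a-c$ is readable: it equals $-1$, $0$ or $1$ if two, one or none of the words $w,u$ begin with $a$.

Let $g:=\min(c,\theta)$. We first show that $[g]$ is maintained. At an exceptional point, $g\circ a\in\{0,1\}$ is readable from $[\theta]\circ a$ and the first letters of the new words. At any other point, $g\circ a\geqslant t$ means that $\theta\circ a\geqslant t$ and $c\geqslant t-\eta$. Let $b\geqslant1$ bound the increments of $\theta$. If $\theta\circ a\geqslant t$, then $\theta\geqslant t-b$. In that case $c\geqslant t-\eta$ holds if and only if $g\geqslant t-b$ and the words $w,u$ have equal non-blank entries at all positive positions in $(t-b,t-\eta]$. So $[g]\circ a$ is derived.

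Now consider the counter
\[
\phi:=\max\big(-(\theta-D)^+,\ \min(f,(\theta-D)^+)\big).
\]
We show that $[g-\phi]$ is maintained. There are two cases, and it is readable which one occurs. If $\phi=0$ or $\phi\circ a=0$, then $\phi\circ a$ is bounded and readable, and $[g-\phi]\circ a$ is the corresponding shift of $[g]\circ a$. Otherwise $\theta>D\geqslant c$ before and after applying $a$. Then $g=c$ at both points, so the increment of $g$ is bounded and readable, also in the exceptional case. Hence $[g-\phi]\circ a$ is a shift of $[g-\phi]$ by a bounded readable amount.

Where $\theta\geqslant D+|f|$, we have $g-\phi=c-f$. So the entry of $[g-\phi]$ at $0$ is the required function.
\end{proof}

Let $c_x$ and $c_p$ be the lengths of the common prefixes of $w$ with $x'$ and with $p$. We apply the lemma to them with
\[
\theta_x:=100\min(D-\ell,\ \delta-1)\qquad\text{and}\qquad\theta_p:=100\min\big(D-\ell,\ (\rho'-1-\delta)^+\big).
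\]
The exceptional points are the following ones.
\begin{compactitem}
\item For both words, the points where $a$ fixes $w$. There $\ell=D$ or $\ell=1$.
\item For both words, the points where $\{e,a\}$ is a cut of $O_{n+1}$. There $\theta_x=0$ and $|p|=1$ before and after the move.
\item For $p$, also the points where $\delta=\rho'$ or $\delta\circ a=\rho'$. There $\theta_p=0$ before and after the move.
\end{compactitem}
This verifies (ii), and (i) follows from the proof of Lemma~\ref{lemma:basic}.

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
To reach \eqref{eq:goal}, it remains to derive $x_n$ and $y_n$ from $\cR_n$. Let $s$ be the $n$-site at the end of $w$, let $R=R(s)$, and put $h:=\ell-R$.

We first show that $R$ can be read from $\cR_n$ when $\ell\leqslant300\rho$. If $\delta>450\rho$, no cut of $O_{n+1}$ is within distance $150\rho$ of $s$, and $R=100\rho$. If $\delta\leqslant450\rho$, only the last edge of $p$ can be such a cut. Its distance from $s$ is
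\[
\max\big(\ell+\delta-1-2c_p,\ |\ell-\delta|\big).
\]
So $R=200\rho$ if and only if $|\ell-\delta|\leqslant150\rho$ and $c_p\geqslant f:=\lceil(\ell+\delta-1-150\rho)/2\rceil$. Here $|f|\leqslant300\rho$ and $\theta_p\geqslant70000\rho$, so Lemma~\ref{lemma:compare} decides this.

It follows that the three cases below can be distinguished by reading $\cR_n$. (If $\ell>300\rho$, we are in the first one.)

\smallskip\noindent
\emph{Case 1: $h>10\rho$.} No core comes within distance $10\rho$ of the root, so $O_n=O_{n+1}$ there. Hence $x_n=x'|_\rho$. Moreover $y_n=y'|_\rho$ if $\delta\leqslant\rho$, and $y_n$ is empty otherwise.

\smallskip\noindent
\emph{Case 2: $h<-10\rho$.} All vertices within distance $10\rho$ of the root belong to the core of $s$. Hence $x_n=w^-|_\rho$, where $w^-$ is $w$ without its last letter. Moreover $y_n=w$ if $\ell\leqslant\rho$, and $y_n$ is empty otherwise.

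\smallskip\noindent
\emph{Case 3: $|h|\leqslant10\rho$.} By \eqref{eq:margin}, $\delta\geqslant40\rho$. So in the ball of radius $30\rho$ around the root, every edge carries an $O_{n+1}$-arrow and every vertex has an outgoing one. In this ball the arrows on the path $x'$ point away from the root, and all others point towards it. Hence an arrow in the ball points away from $s$ if and only if it lies on exactly one of the paths $w$ and $x'$.

The only cuts of $O_n$ in the ball are exits, i.e.\ edges at distance $R$ from $s$ which carry such an arrow. The $t$-th edge of $w$ has distance $\ell-t$ from $s$. For $t>c_x$, the $t$-th edge of $x'$ has distance $\ell-2c_x+t-1$ from $s$, as long as it lies in the ball. This leaves two possibilities.
\begin{compactitem}
\item $c_x<h$. The path $x'$ stays outside the core within the ball, so $x_n=x'|_\rho$. The only exit in the ball is the $h$-th edge of $w$. So $y_n=w|_\rho$ if $h\leqslant\rho$, and $y_n$ is empty otherwise.
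\item $c_x\geqslant h$. The root lies in the core, or $x'$ enters the core along $w$, so $x_n=w|_\rho$. The only possible exit in the ball is edge number $2c_x-h+1$ of $x'$. So $y_n=x'|_\rho$ if $c_x<\lceil(\rho+h)/2\rceil$, and $y_n$ is empty otherwise.
\end{compactitem}
In Case 3 we have $\theta_x\geqslant3000\rho$. Therefore Lemma~\ref{lemma:compare}, applied for each of the two possible values of $R$, decides both comparisons involving $c_x$. This proves \eqref{eq:goal}.

\smallskip
For $n\geqslant0$ let $f_{(n,t)}$ be the tuple of the entries at $t$ of all registers in $\cR_n$. For $n<0$ let it be a constant extra symbol. By \eqref{eq:goal} for $n$ and $n+1$, each $r\circ a$ with $r\in\cR_n$ is derived from $\cR_n$ and $\cR_{n+1}$, by a rule that does not depend on $n$. This is condition (i) of Definition~\ref{def:chart}. The function $O_0(e)$ is the first entry of $x_0$, hence readable from $\cR_0$. It is paradoxical, because at most one of the four edges at the root is a cut of $O_0$. This is condition (ii).
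\end{proof}

\subsection{The role of the generic factor}\label{subsec:proof-minimal}

The compact group $K:=\prod_n\Sym(\Omega_n)$ acts transitively on $\Omega$, by isometries of the usual product metric, and $\Gamma$ acts through a homomorphism to $K$. The next lemma is the classical construction of generalized Morse sequences, cf.\ \cite{Keane}.

\begin{lemma}\label{lemma:Morse}
There is a closed set $Y\subseteq\Omega^\Z$ which is minimal under the shift and invariant under the coordinatewise action of $K$.
\end{lemma}
\begin{proof}
Let $K_j:=\prod_{n\leqslant j}\Sym(\Omega_n)\leqslant K$. Let the block $A_0$ consist of one point of $\Omega$, and let $A_{j+1}$ be the concatenation of the blocks $\lambda A_j$ $(\lambda\in K_j)$, beginning with $A_j$. Let $Y$ be the set of sequences all of whose finite blocks are limits of subblocks of blocks $\kappa A_j$ $(\kappa\in K,\ j\geqslant0)$. It is non-empty, closed, and invariant under the shift and under $K$.

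Consider a block of a point of $Y$ and some $\varepsilon>0$. The block is $\varepsilon$-close to a subblock of some $\kappa A_j$, where we may take $j$ so large that $K_j$ is $\varepsilon$-dense in $K$ for the uniform metric. Every $K$-translate of $A_{j+1}$ contains a block $\varepsilon$-close to $\kappa A_j$, and each $A_i$ with $i>j$ is a concatenation of such translates. So every block of length $2|A_{j+1}|$ of every point of $Y$ contains a block $3\varepsilon$-close to the given one. Hence $Y$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:minimal}]
The group $\Z\times\Gamma$ acts on the space $Y$ of Lemma~\ref{lemma:Morse}. The coordinate maps $Y\to\Omega$ are $K$-equivariant and $\Omega$ is a homogeneous $K$-space, so they are open. Therefore
\[
Y_0:=\{y\in Y:\ y(i)\in\Omega^0\text{ for all }i\in\Z\}
\]
is residual, and it is invariant under $\Z\times\Gamma$. By Lemma~\ref{lemma:generic}, $\psi(y):=\varphi(y(0))$ defines a continuous $\Gamma$-equivariant map from $Y_0$ to $W$. The system $W$ has a chart of rank two by Proposition~\ref{prop:chart}, and $G_1,G_2$ carry relays by Lemma~\ref{lemma:relay}. Now apply Proposition~\ref{prop:encoding} with $G_0=\Z$. For $\Z^d$ take $G_1=\Z^2$ and $G_2=\Z^{d-3}$.
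\end{proof}

\begin{remark}
No continuous factor map could take the place of the generic one in this proof. On $Z=Y\times T_1\times T_2$ the group $\Gamma$ acts through the compact group $K$. So it preserves a probability measure on $Z$ and on each of its continuous $\Gamma$-equivariant images. By Lemma~\ref{lemma:transport}, the residual set $Z_0$ on which $\pi$ is defined is a null set for every $\Gamma$-invariant probability measure on $Z$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AlonSpencer} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{AS} N.~Aubrun and M.~Sablik, Simulation of effective subshifts by two-dimensional subshifts of finite type, \emph{Acta Appl. Math.} 126 (2013), 35--63.
\bibitem{CCKP} S.~Coles, V.~Cyr, B.~Kra and R.~Pavlov, Stable covers of subshifts, arXiv:2602.04097.
\bibitem{CG} M.~I.~Cortez and J.~G\'omez, Almost 1-1 extensions of Furstenberg--Weiss type and test for amenability, preprint, 2024.
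\bibitem{CK} V.~Cyr and B.~Kra, Characteristic measures for language stable subshifts, \emph{Monatsh. Math.} 201 (2023).
\bibitem{vdDW} L.~van den Dries and A.~J.~Wilkie, Gromov's theorem on groups of polynomial growth and elementary logic, \emph{J. Algebra} 89 (1984), 349--374.
\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.
\bibitem{FSZ} J.~Frisch, B.~Seward and A.~Zucker, Minimal subdynamics and minimal flows without characteristic measures, \emph{Forum Math. Sigma} 12 (2024).
\bibitem{FT} J.~Frisch and O.~Tamuz, Characteristic measures of symbolic dynamical systems, \emph{Ergodic Theory Dynam. Systems} 42 (2022); arXiv:1908.02930.
\bibitem{Gromov} M.~Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981), 53--73.
\bibitem{Hochman} M.~Hochman, On the dynamics and recursive properties of multidimensional symbolic systems, \emph{Invent. Math.} 176 (2009), 131--167.
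\bibitem{HY} W.~Huang and X.~Ye, Generic eigenvalues, generic factors and weak disjointness, \emph{Contemp. Math.} 567 (2012), 119--142.
\bibitem{Keane} M.~Keane, Generalized Morse sequences, \emph{Z. Wahrscheinlichkeitstheorie verw. Geb.} 10 (1968), 335--353.
\bibitem{Keller} G.~Keller, Maximal equicontinuous generic factors and weak model sets, \emph{Discrete Contin. Dyn. Syst.} 40 (2020); arXiv:1610.03998.
\end{thebibliography}

\end{document}
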